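# Ratios of harmonic functions on Cantor sets: Volberg's one-phase problem and the dimension drop for conformal repellers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Volberg conjectured that two positive harmonic functions vanishing on a regular planar Cantor set cannot have a nonconstant real-analytic ratio on it. We settle this problem. If the ratio is merely Lipschitz, then either the functions are proportional or a dense open part of the set lies on $C^{1,\gamma}$ arcs. The second case does occur with a nonconstant analytic ratio, so the conjecture as stated is false. The positive result implies that harmonic measure on every conformal Cantor repeller has dimension strictly smaller than the repeller.

## 1. Introduction

Write $B(p,r)$ for an open disc and $d(z)=\operatorname{dist}(z,K)$. Let $L\ge4$. A compact set $K\subset\mathbb C$ with more than one point is an *$L$-uniform Cantor set* if:

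* **(P)** for $p\in K$ and $0<r\le\operatorname{diam}K$ there is $q\in K$ with $r/L\le|q-p|\le r$;
* **(D)** for $r>0$, every component of $\{d<r\}$ has diameter at most $Lr$.

Ahlfors regular sets of dimension $s\in(0,1)$ are examples. Up to changing $L$, the class is stable under bi-Lipschitz maps and under passing to nonempty compact relatively open subsets. A *portion* of $K$ is a nonempty relatively open subset. Arcs are open, regular and embedded.

For a domain $D$ meeting $K$, let $\mathcal G(D)$ be the space of continuous real functions on $D$ that vanish on $K\cap D$ and are harmonic in $D\setminus K$. Let $\mathcal G^+(D)$ consist of those that are positive off $K$. A function $v\in\mathcal G^+(D)$ is subharmonic, with Riesz measure $\mu_v=\Delta v/2\pi$. The set $D\setminus K$ is connected because $K$ is totally disconnected.

### The one-phase problem

Suppose $u,v\in\mathcal G^+(D)$ and the boundary values of $u/v$ on $K\cap D$ are those of a real-analytic function $R$, for instance $R=|A|$ with $A$ holomorphic. Vardakis and Volberg [VV] conjectured that no Cantor set admits a nontrivial such triple. Volberg [V2, Conjectures 1.3, 1.4, 1.5, 1.7] gave four precise versions. The last assumes in addition that the Green function is comparable to $d^s$. The meaningful case is that of $R$ nonconstant on $K$, since for $K\subset\mathbb R$ one can add $\operatorname{Im}z$ to $v$.

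The simply connected analogue is treated in [VV]. For Cantor sets, the best result I know is [V2, Theorem 3.1]. It assumes that $K\subset\mathbb R$, that the Green function is comparable to $d^s$, and that $R$ is real analytic.

**Theorem 1.** *For each $L$ there is $\beta=\beta(L)\in(0,1)$ with the following property. Let $K$ be an $L$-uniform Cantor set, $u\in\mathcal G(D)$ and $v\in\mathcal G^+(D)$. If $|\nabla(u/v)|\le Cd^{\beta-1}$ near some point of $K\cap D$, in particular if $u/v$ is $\beta$-Hölder there, then $u/v$ is constant.*

The next theorem assumes regularity only on $K$. Its hypothesis $\Delta u=R\,\Delta v$ holds whenever $u/v$ has continuous boundary values $R$ on $K\cap D$ (see §4).

**Theorem 2 (rigidity).** *There are $\beta,\gamma\in(0,1)$, depending only on $L$, with the following property. Let $K,u,v$ be as above, and let $\Delta u=R\,\Delta v$ with $R$ locally $\beta$-Hölder on $K\cap D$.*

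1. *Either $u=\lambda v$ for a constant $\lambda$, or there is a dense relatively open subset of $K\cap D$ near each point of which $K$ lies on a $C^{1,\gamma}$ arc.*
2. *If $K\cap D\subset\mathbb R$ and $D,u,v$ are invariant under $z\mapsto\bar z$, then $u=\lambda v$.*
3. *If $R$ is Lipschitz, it is locally constant on every portion of $K\cap D$ that lies on a real-analytic arc.*

So the conjecture holds, even for Lipschitz ratios, whenever no portion of $K$ lies on a $C^1$ arc. This exception cannot be removed.

**Theorem 3 (counterexample).** *For every $s\in(0,1/8]$ there are an $s$-Ahlfors regular Cantor set $K$, a number $\tau>0$ and $u\in\mathcal G(\mathbb C)$ such that:*

* *the Green function $v$ of $\mathbb C\setminus K$ with pole at infinity satisfies $v\asymp d^s$ near $K$;*
* *$u>0$ off $K$ in a neighbourhood of $K$;*
* *$u/v$ has boundary values $|e^{\tau z}|$ on $K$, and this function is injective on $K$.*

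By Theorem 2(3), no portion of this set lies on an analytic arc. Theorem 3 therefore disproves all four conjectures, and the one in [VV].

### Dimension drop

The one-phase problem was motivated by dynamics. Call an injective holomorphic map $g:U\to\mathbb C$ a *$K$-map* if $g^{-1}(K)=K\cap U$. A *conformal Cantor set* is a compact, totally disconnected, $s$-Ahlfors regular set $K$, with $s>0$, for which there are $r_*,c_*>0$ such that:

* **(S)** for $p\in K$ and $0<r\le r_*$ there are $q\in K$ and a $K$-map $g:B(q,r_*)\to B(p,r)$ with $g(q)=p$ and $|g'(q)|\ge c_*r$.

By the standard distortion and measure estimates [PU, Su], this class contains all conformal Cantor repellers. After a Möbius change of coordinate it also contains all totally disconnected Julia sets of hyperbolic rational maps, and all limit sets of Schottky groups of rank at least two.

**Theorem 4.** *The harmonic measure $\omega$ of the complement of a conformal Cantor set $K$ satisfies $\dim_H\omega<\dim_HK$.*

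Here $\dim_H\omega$ is the infimum of the dimensions of Borel sets of full measure. Theorem 4 proves [V2, Conjecture 2.8]. The inequality was previously known in the following cases:

* dimension at least one [Ca, JW];
* piecewise linear repellers and repellers in a line [MV, V1], with extensions in [UZ, BZ];
* Cantor Julia sets of polynomials [Zd];
* Ahlfors regular subsets of a line with $1/2\le s<1$ [To];
* uniformly non-flat Ahlfors regular sets with $s$ sufficiently close to $1$ [Az, CT].

Ahlfors regularity alone does not suffice for any $s<1$ [DJJ, CJT].

### Method

We use the idea of Batakis and Zdunik [BZ]: renormalise until an approximate relation between potentials becomes exact, then exclude the limit by rigidity. Their paper treats piecewise linear constructions. It mentions general repellers as open and does not consider the one-phase problem.

Their idea is applied in Lemma 7, Lemma 9 and §6. The main new ingredient is the monotonicity formula of Lemma 6.

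## 2. Basic estimates

Let $K$ be $L$-uniform and $v\in\mathcal G^+(D)$. Put $V(p,r)=\sup_{B(p,r)}v$. Call $B(p,r)$ *admissible* if $p\in K$, $r\le\operatorname{diam}K$ and $B(p,10Lr)\subset D$.

For $p\in K$, let $U(p,r)$ be the component of $\{d<r\}$ containing $p$, with its holes filled in. Its boundary is connected, $d=r$ on that boundary, and
$$B(p,r)\subset U(p,r)\subset B(p,Lr).$$

**Lemma 5.** *There are $0<\alpha<1<N$ such that, for admissible $B(p,r)$:*

* (a) *$v(z)\ge c_\varepsilon V(p,r)$ if $|z-p|\le r$ and $d(z)\ge\varepsilon r$;*
* (b) *$c(\rho/r)^N\le V(p,\rho)/V(p,r)\le C(\rho/r)^\alpha$ for $0<\rho\le r$;*
* (c) *$\mu_v(B(p,r))\asymp V(p,r)$.*

*All constants depend only on $L$, and in (a) also on $\varepsilon$.*

*Proof.* (a) Let $z'\in\partial U(p,r)$ and $\rho=\varepsilon r/(2L)$. The finitely many maximal sets $U(q,\rho)$ are disjoint and cover $\{d<\rho\}$. Their closures miss $z$ and $z'$. Follow the segment $[z,z']$, going around these sets along their boundaries. This gives a connected subset of $B(p,2Lr)\cap\{d\ge\rho\}$ containing both points. Harnack's inequality gives $v(z')\le C_\varepsilon v(z)$, and the maximum principle in $U(p,r)$ gives (a). Only $B(p,3Lr)\subset D$ was used.

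(b) Apply (a), at radius $2r$, to a point of $\partial U(p,r/(2L))$. This gives $V(p,2r)\le CV(p,r)$, and hence the lower bound.

By [Po], (P) implies that $K\cap\overline B(p,r)$ has logarithmic capacity at least $cr$. Consequently the harmonic measure of $K$ in $B(p,r)\setminus K$ is at least $c'$ throughout $B(p,r/2)$; see [An]. So $V(p,r/2)\le(1-c')V(p,r)$, which gives the upper bound.

(c) By Jensen's formula, the mean of $v$ on $\partial B(p,r)$ is
$$J(r)=\int_0^r\mu_v(B(p,t))\,\frac{dt}t.$$
Thus $\mu_v(B(p,r))\log2\le J(2r)\le CV(p,r)$.

By (D), the circle $\partial B(p,r)$ contains a point with $d\ge r/L$. So (a) gives $J(r)\ge cV(p,r)$. For a small fixed $\eta$, (b) now gives
$$\mu_v(B(p,r))\log(1/\eta)\ge J(r)-J(\eta r)\ge\tfrac c2V(p,r).\qquad\square$$

In particular, near any given point of $K\cap D$,
$$c\,d^N\le v\le C\,d^\alpha,\tag{1}$$
with constants depending on $v$ and the point.

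Let $u\in\mathcal G(D)$ and $h=u/v$. The gradient estimate for the harmonic function $u-h(z)v$, together with Harnack's inequality, gives
$$|\nabla h(z)|\le\frac C{d(z)}\operatorname*{osc}_{B(z,d(z)/2)}h\qquad\text{if }B(z,d(z))\subset D.\tag{2}$$
The maximum principle for the functions $u-\lambda v$ gives, for admissible discs,
$$\mathrm O(p,r):=\operatorname*{osc}_{B(p,r)\setminus K}h\le\operatorname*{osc}_{\partial U(p,r)}h.\tag{3}$$

## 3. Proof of Theorem 1

Assume that $h=u/v$ is not constant. Off $K$ it satisfies
$$v\,\Delta h+2\nabla v\cdot\nabla h=0.\tag{4}$$

Near $z_0\notin K$, expand the nonzero harmonic function $u-h(z_0)v$ and divide by $v$. With $\partial=\partial/\partial z$, this gives
$$\partial h=c(z-z_0)^m+O(|z-z_0|^{m+1}),\qquad c\ne0,\ m\ge0.$$
So the zeros of $\partial h$ are isolated and have positive index. Define, almost everywhere,
$$\Phi=\frac{(\nabla v\cdot\nabla h)^2}{2\pi\,v\,|\nabla h|^2}.$$

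### The monotonicity formula

Fix $p_0\in K\cap D$, a small $\rho>0$, and $0<t_0<\min_{\partial U(p_0,\rho)}v$. Put $W=U(p_0,\rho)\cap\{v<t_0\}$. Then $K\cap W$ is compact, and (1) and (2) hold on $W$. Write $\mu=\mu_v$, and multiply $u,v$ by a constant so that $\mu(W)=1$.

For $0<t<t_0$ set
$$W_t=W\cap\{v<t\},\qquad\Gamma_t=W\cap\{v=t\},\qquad d\sigma_t=\tfrac1{2\pi}|\nabla v|\,ds\ \text{ on }\Gamma_t.$$
Call $t$ *regular* if neither $\nabla v$ nor $\nabla h$ vanishes on $\Gamma_t$. The other values have no accumulation point in $(0,t_0)$. For regular $t$, Green's formula gives
$$\sigma_t(\partial P)=\mu(P)\quad\text{for every component }P\text{ of }W_t.\tag{5}$$
In particular $\sigma_t$ is a probability measure. Fix a regular $t_1$ and define
$$M(t)=\int_{\Gamma_t}\log|\nabla h|\,d\sigma_t,\qquad E(t)=\int_{W_{t_1}\setminus W_t}\Phi\,dA.$$

**Lemma 6.** *There is a constant $C$ such that $M(t)\ge2E(t)-C$ for $0<t<t_1$.*

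Averaging $\log|\nabla v|$ over level curves is a device of [Ca, JW], and related identities for the logarithm of a gradient appear in [Al]. Here we average $\log|\nabla(u/v)|$.

*Proof.* Near a regular level use the conformal coordinate $\zeta=v+i\tilde v=t+i\theta$, where $\tilde v$ is a harmonic conjugate. Then $\zeta'=2\partial v$ and $d\sigma_t=d\theta/2\pi$. Write locally
$$\log\partial h=\ell+i\psi,\qquad\partial h\,\overline{\partial v}=\tfrac14|\nabla h||\nabla v|e^{i\vartheta},$$
so that $\vartheta$ is the angle between the two gradients, up to sign. By (4),
$$\frac\partial{\partial\bar\zeta}\log\partial h=\frac{\Delta h/4}{2\,\partial h\,\overline{\partial v}}=-\frac{e^{-i\vartheta}\cos\vartheta}t.$$
Taking real parts gives $\ell_t-\psi_\theta=-2t^{-1}\cos^2\vartheta$. Integrating in $\theta$,
$$M'(t)=\operatorname{ind}(t)-\frac2t\int_{\Gamma_t}\cos^2\vartheta\,d\sigma_t,\tag{6}$$
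where $\operatorname{ind}(t)$ is the total winding number of $\partial h$ along the oriented boundary of $W_t$. Zeros of $\partial h$ have positive index, so $\operatorname{ind}(t)\le\operatorname{ind}(t_1)$ for regular $t<t_1$.

Next, $M$ is continuous at a non-regular value $t_*$. Near a point of $\Gamma_{t_*}$ choose a conformal coordinate $\xi$ with $v-t_*=\operatorname{Re}\xi^k$. There $\Gamma_t$ consists of the branches $\xi=(t-t_*+i\theta)^{1/k}$. On them $|\log|\nabla h||\le C(1+|\log|\theta||)$, uniformly in $t$. A partition of unity and dominated convergence give the continuity.

We can therefore integrate (6) from $t$ to $t_1$. By the coarea formula,
$$M(t_1)-M(t)\le|\operatorname{ind}(t_1)|\,t_1-2E(t).\qquad\square$$

### A gain at every doubling scale

Put $T=2L$.

**Lemma 7.** *For every $\Lambda\ge1$ there is $\eta=\eta(L,\Lambda)>0$ such that, if $B(p,Tr)$ is admissible and $\mathrm O(p,Tr)\le\Lambda\,\mathrm O(p,r)$, then*
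$$\int_{B(p,Tr)\cap\{d>r/4\}}\Phi\,dA\ge\eta\,V(p,r).$$

*Proof.* The statement is invariant under similarities, under multiplication of $v$ by a positive constant, and under affine changes of $h$. So we may assume
$$p=0,\quad r=1,\quad V(0,1)=1,\quad\mathrm O(0,1)=1,\quad|h|\le\Lambda\text{ on }B(0,T)\setminus K.$$

Suppose the integrals tend to zero along a sequence $K_k,u_k,v_k$. Let $U_k$ be the set $U(0,1)$ for $K_k$. Pass to a subsequence along which $\partial U_k$ converges to a continuum $\Sigma$ in the Hausdorff metric. Let $\Omega$ be the open $1/2$-neighbourhood of $\Sigma$. It is connected and, for large $k$, contained in the region of integration.

By Lemma 5, $v_k\asymp1$ on $\Omega$. After a further extraction, $u_k$ and $v_k$ converge locally uniformly in $\Omega$ to harmonic functions $u$ and $v>0$. By (3), $h=u/v$ has oscillation at least $1$ on $\Sigma$. The gradients $\nabla h_k$ are locally bounded and the integrals tend to zero, so $\nabla v\cdot\nabla h=0$ in $\Omega$.

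By (4), $h$ is harmonic. The meromorphic function $\partial v/\partial h$ takes only imaginary values, so it is constant. Hence $\nabla v=\kappa\nabla^\perp h$ in $\Omega$ for some real $\kappa$.

Let $\chi_k$ be the convolution of $1_{U_k}$ with a fixed mollifier supported in $B(0,1/4)$. For large $k$, the gradients $\nabla\chi_k$ are uniformly bounded and supported in a fixed compact subset of $\Omega$. Integration by parts gives $\int\nabla\chi_k\cdot\nabla^\perp h=0$. Therefore
$$2\pi\mu_{v_k}(B(0,\tfrac12))\le-\int\nabla\chi_k\cdot\nabla v_k=-\int\nabla\chi_k\cdot\nabla(v_k-v)\longrightarrow0.$$
This contradicts Lemma 5(b),(c). $\square$

### Counting scales

Below, $c_L$ and $C_L$ depend only on $L$. Other constants may depend on $u,v,W$, but not on $r,t,n$.

Let $r$ be small. By (1), there is a regular $t\asymp r^N$ such that $v>t$ on $W\cap\{d=r/(2L)\}$. If $P$ is a component of $W_t$ and $p\in K\cap P$, then
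$$P\subset U(p,r/(2L))\subset B(p,r/2).$$
For $z\in\partial P$ we thus have $B(z,d(z)/2)\subset B(p,r)$, and $d(z)\ge ct^{1/\alpha}$ by (1). So (2) gives
$$\log|\nabla h(z)|\le\log\mathrm O(p,r)+\frac N\alpha\log\frac1r+C.$$
Average using (5). Since $M(t)\ge-C$ by Lemma 6,
$$\int_W\log\mathrm O(p,r)\,d\mu(p)\ge-\frac N\alpha\log\frac1r-C.\tag{7}$$

Choose $r_0$ so small that all discs $B(p,2r_0)$ with $p\in K\cap W$ are admissible and contained in $W_{t_1}$. Put $r_j=r_0T^{-j}$, $\Lambda=T^{2N/\alpha}$ and
$$F_j=\{p\in K\cap W:\mathrm O(p,r_{j-1})\le\Lambda\,\mathrm O(p,r_j)\}.$$
The oscillation increases with the radius. Telescoping and (7) give
$$\sum_{j=1}^n(1-\mu(F_j))\log\Lambda\le\int_W\log\frac{\mathrm O(p,r_0)}{\mathrm O(p,r_n)}\,d\mu\le\frac N\alpha\,n\log T+C.$$
Hence $\sum_{j\le n}\mu(F_j)\ge n/2-C$.

Take a maximal $2r_{j-1}$-separated subset of $F_j$. The discs of radius $r_{j-1}$ about its points are disjoint, and their doubles cover $F_j$. Lemmas 5 and 7 yield
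$$\mu(F_j)\le C_L\int_{W_{t_1}\cap\{r_j/4<d<r_{j-1}\}}\Phi\,dA.$$
Each point lies in at most two of these layers. By (1), the first $n$ layers lie in $\{v\ge cr_n^N\}$. Thus $E(cr_n^N)\ge c_Ln-C$, and Lemma 6 gives
$$M(cr_n^N)\ge2c_Ln-C.\tag{8}$$

Now suppose $|\nabla h|\le Cd^{\beta-1}$ on $W\setminus K$. By (2), this holds if $h$ is $\beta$-Hölder near $p_0$. Since $d\ge ct^{1/\alpha}$ on $\Gamma_t$,
$$M(cr_n^N)\le(1-\beta)\frac N\alpha\,n\log T+C.$$
This contradicts (8) for large $n$ if $1-\beta<2c_L\alpha/(N\log T)$. Theorem 1 follows. $\square$

## 4. Proof of Theorem 2

We first justify the remark before the theorem. Suppose $u/v$ has continuous boundary values $R$. Near $p\in K\cap D$, the functions $\varepsilon v\pm(u-R(p)v)$ are nonnegative, vanish on $K$ and are harmonic off $K$. So they are subharmonic, and $|\Delta u-R(p)\Delta v|\le\varepsilon\Delta v$ near $p$. Since $p$ and $\varepsilon$ are arbitrary, $\Delta u=R\,\Delta v$.

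Increase the exponent $\beta<1$ of Theorem 1 so that $\gamma:=\alpha+\beta-1>0$. Under the hypotheses of Theorem 2, put
$$u_p=u-R(p)v,\qquad p\in K\cap D.$$
Let $H_{p,r}$ be the harmonic function in $B(p,r)$ with boundary values $u_p$. In this section, estimates are uniform for $p,q$ in a compact subset of $K\cap D$ and for small $r$, $|z-p|$ and $|p-q|$.

**Lemma 8.** *There is $a:K\cap D\to\mathbb R^2$ such that*
$$\sup_{B(p,r)}|u_p-H_{p,r}|+r\,|\nabla H_{p,r}(p)-a(p)|\le Cr^\beta V(p,r),\tag{9}$$
$$|u_p(z)-a(p)\cdot(z-p)|\le C|z-p|^{1+\gamma},\tag{10}$$
$$|a(p)-a(q)|\le C|p-q|^\gamma,\qquad|a(p)\cdot(q-p)|\le C|p-q|^{1+\gamma}.\tag{11}$$

*Proof.* In $B(p,r)$ we have $|\Delta u_p|\le Cr^\beta\Delta v$. So the functions
$$\pm(u_p-H_{p,r})+Cr^\beta(v-V(p,r))$$
are subharmonic, and they are nonpositive on the boundary. This bounds the first term of (9).

For $r/2\le\rho\le r$ it follows that, on $B(p,r/2)$,
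$$|H_{p,r}-H_{p,\rho}|\le Cr^\beta V(p,r)\le Cr^{1+\gamma}.$$
Apply interior derivative estimates to these harmonic differences. Summing over the scales $2^{-j}r$, and using Lemma 5(b) and $\gamma>0$, shows that $a(p)=\lim_{r\to0}\nabla H_{p,r}(p)$ exists and that (9) holds.

Summing instead over the scales $2^jr$, up to a fixed radius, gives $|D^2H_{p,r}|\le Cr^{\gamma-1}$ on $B(p,r/4)$. Since $u_p(p)=0$, Taylor's formula with $r=5|z-p|$ gives (10).

Taking $z=q$ in (10) gives the second estimate in (11). For the first, let $r=|p-q|$. On $B(p,r)$ we have $|u_p-u_q|=|R(p)-R(q)|\,v\le Cr^{1+\gamma}$. By (10), the affine function $a(p)\cdot(z-p)-a(q)\cdot(z-q)$ is then $O(r^{1+\gamma})$ on that disc. So its gradient is $O(r^\gamma)$. $\square$

**Lemma 9.** *If $a$ vanishes on a portion of $K\cap D$, then $u/v$ is constant.*

*Proof.* Choose a nonempty compact relatively open set $F\subset K\cap D$ on which $a=0$. For $p\in F$ and $0<r\le r_0$, with $r_0$ small, put
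$$S(p,r)=\sup_{B(p,r)}|u_p|,\qquad\Theta(p,r)=\frac{S(p,r)}{r^\beta V(p,r)}.$$
We claim that $\Theta$ is bounded.

Suppose not. Choose $(p_k,r_k)$ at which $\Theta$ is at least half its finite supremum over $F\times[1/k,r_0]$. Then $\Theta(p_k,r_k)\to\infty$ and $r_k\to0$, and for large $k$ we have $\Theta(p_k,4r_k)\le2\Theta(p_k,r_k)$. Write $S_k=S(p_k,r_k)$. By Lemma 5(b),
$$S(p_k,4r_k)\le CS_k,\qquad r_k^\beta V(p_k,4r_k)=o(S_k).$$

The functions $f_k(z)=u_{p_k}(p_k+r_kz)/S_k$ are thus uniformly bounded on $B(0,4)$. By (9), they are within $o(1)$ of harmonic functions there. A subsequence converges locally uniformly to a harmonic $f$ with
$$f(0)=0,\qquad\sup_{B(0,1)}|f|=1.$$

Fix $\delta\in(0,1)$. By (P), there are $q_k\in F$ such that, along a subsequence, $(q_k-p_k)/r_k\to\xi$ with $\delta/L\le|\xi|\le\delta$. By (9), the Hölder bound on $R$, and $a(q_k)=0$,
$$\sup_{B(q_k,r_k)}|H_{q_k,r_k}-u_{p_k}|=o(S_k),\qquad r_k|\nabla H_{q_k,r_k}(q_k)|=o(S_k).$$
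So the harmonic functions $H_{q_k,r_k}(p_k+r_kz)/S_k$ converge to $f$ near $\xi$, and $\nabla f(\xi)=0$. Since $\delta$ is arbitrary, the zeros of the holomorphic function $\partial f$ accumulate at $0$. Thus $f\equiv0$, a contradiction. This proves the claim.

Let $z\notin K$ be near $F$, and let $p\in F$ be a nearest point. The claim and Lemma 5(a) give $|h(z)-R(p)|\le Cd(z)^\beta$, where $h=u/v$. As $R$ is $\beta$-Hölder, the oscillation of $h$ on $B(z,d(z)/2)$ is at most $Cd(z)^\beta$. By (2) and Theorem 1, $h$ is constant. $\square$

*Proof of Theorem 2.* (1) If $u/v$ is not constant, Lemmas 8 and 9 show that $\{a\ne0\}$ is open and dense in $K\cap D$. The estimates (11) are the hypotheses of Whitney's extension theorem [St, Chapter VI] for the jet $(0,a)$. So locally there is a $C^{1,\gamma}$ function on the plane that vanishes on $K$ and has gradient $a$ there. Near a point with $a\ne0$, its zero set is a $C^{1,\gamma}$ arc.

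(2) By symmetry and (10), the vertical component of $a$ vanishes. By (11) and (P), so does the horizontal component. Apply Lemma 9.

(3) Straighten the arc locally by a conformal map, and replace $u,v$ by their even parts. Symmetrisation does not change Laplacians supported on $\mathbb R$. The change in $L$ is harmless because $R$ is Lipschitz. By (2), $R\,\Delta v=\lambda\Delta v$ locally. Since $\mu_v$ has full support by Lemma 5(c), $R$ is locally constant. $\square$

## 5. Proof of Theorem 3

We run the balancing construction of David, Jeznach and Julia [DJJ] on a variable Lipschitz graph, and then choose the graph by a fixed point argument.

Put $\rho=2^{-1/s}\le1/256$. Let $\mathcal F\subset C[-3,3]$ be the compact convex set of real $\frac12$-Lipschitz functions with $f(0)=0$. For $f\in\mathcal F$ put
$$Z_f(x)=x+if(x),\qquad k_f(x,\xi)=\log|Z_f(x)-Z_f(\xi)|.$$
The kernel is symmetric and satisfies
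$$0\le k_f(x,\xi)-\log|x-\xi|\le1,\qquad|\partial_xk_f(x,\xi)|\le\frac2{|x-\xi|}\ \text{ a.e.}\tag{12}$$

### Step 1: an equilibrium measure on each graph

We define points $x_I$, indexed by words $I\in\{+,-\}^n$, by
$$x_\emptyset=0,\qquad x_{I\pm}=x_I\pm b_I,\qquad\rho^n/7\le b_I\le2\rho^n.\tag{13}$$
For any such choice, the descendants of $x_I$ lie within $3\rho^n$ of it. If $|I|=j$, the intervals of radius $3\rho^{j+1}$ about $x_{I+}$ and $x_{I-}$ are separated by at least
$$\tfrac27\rho^j-6\rho^{j+1}\ge\rho^j/4.\tag{14}$$

Let $c_0=0$ and $c_{n+1}=c_n+2^{-n-1}n\log\rho$, and put $c_\infty=\lim c_n$. For $|I|=n$ define
$$g(I)=2^{-n}\sum_{|J|=n,\ J\ne I}k_f(x_I,x_J).$$
We choose the $b_I$ inductively so that
$$|g(I)-c_n|\le2^{-n-1}.\tag{15}$$

This holds for $n=0$. Given (15) at level $n$, let $b_I\in[0,2\rho^n]$ solve
$$|Z_f(x_I+b)-Z_f(x_I-b)|=\rho^n\exp\big(2^{n+1}(c_n-g(I))\big).$$
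The right side lies in $[\rho^n/e,\,e\rho^n]$. The left side lies in $[2b,\sqrt5\,b]$, and its square has derivative at least $6b$ almost everywhere. So there is a unique solution. It satisfies (13) and, by induction, depends continuously on $f$.

This choice gives
$$g(I\pm)-c_{n+1}=2^{-n-1}\sum_{J\ne I}\ \sum_{\sigma=\pm}\big[k_f(x_{I\pm},x_{J\sigma})-k_f(x_I,x_J)\big].$$
There are $2^{n-j}$ pairs $(J,\sigma)$ for which the longest common prefix of $I$ and $J$ has length $j<n$. By (12)–(14), each corresponding bracket has absolute value at most $32\rho^{n-j}$. Since $32\sum_{i\ge1}(2\rho)^i\le1/2$, (15) holds at level $n+1$.

Let $E_f$ be the limit Cantor set, and let $m_f$ give mass $2^{-n}$ to each cylinder of level $n$. By (13) and (14), $m_f$ is $s$-Ahlfors regular, uniformly in $f$. It depends weakly continuously on $f$.

Let $x\in E_f$ lie in the cylinder $I$ of level $n$. That cylinder contributes $O(n2^{-n})$ to $\int k_f(x,\xi)\,dm_f(\xi)$. By the estimate just used, the other cylinders contribute $g(I)+O(2^{-n})$. Letting $n\to\infty$,
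$$\int k_f(x,\xi)\,dm_f(\xi)=c_\infty\qquad(x\in E_f).\tag{16}$$

### Step 2: choosing the graph

For $0<\tau\le1$ and $x\in[-3,3]$, put
$$\Psi_f(x)=c_\infty e^{\tau x}+\int(e^{\tau\xi}-e^{\tau x})\,k_f(x,\xi)\,dm_f(\xi).$$
The integrand, defined as zero on the diagonal, is jointly continuous in $(f,x,\xi)$. So $f\mapsto\Psi_f$ is continuous into $C[-3,3]$.

By (12), the integrand is absolutely continuous in $x$, with derivative bounded by $C\tau(1+|\log|x-\xi||)$. Uniform Ahlfors regularity gives $\operatorname{Lip}\Psi_f\le C_s\tau$.

Fix $\tau$ with $C_s\tau\le1/2$. Then $f\mapsto\Psi_f-\Psi_f(0)$ maps $\mathcal F$ continuously into itself. By Schauder's theorem it has a fixed point $f$. Together with (16), this gives
$$\int e^{\tau\xi}k_f(x,\xi)\,dm_f(\xi)=f(x)+\Psi_f(0)\qquad(x\in E_f).\tag{17}$$

### Step 3: the two functions

Let $K=Z_f(E_f)$, $\mu=(Z_f)_*m_f$ and $R(z)=|e^{\tau z}|$. Since $K$ lies on a graph, $R$ is injective on $K$. Define
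$$v(z)=\int\log|z-\zeta|\,d\mu(\zeta)-c_\infty,$$
$$u(z)=\int R(\zeta)\log|z-\zeta|\,d\mu(\zeta)-\operatorname{Im}z-\Psi_f(0).$$
Both functions are continuous, by Ahlfors regularity, and harmonic off $K$. By (16) and (17), both vanish on $K$. So $v$ is the Green function with pole at infinity, and Lemma 5 gives $v\asymp d^s$ near $K$.

Also $\Delta u=R\,\Delta v$. If $z$ is near $K$ and $p\in K$ is a nearest point, (10) gives $|u(z)-R(p)v(z)|\le Cd(z)$. Therefore
$$u(z)/v(z)=R(p)+O(d(z)^{1-s}).$$
Thus $u/v$ has boundary values $R$, and $u>0$ off $K$ in a neighbourhood of $K$. $\square$

## 6. Proof of Theorem 4

Let $K$ be a conformal Cantor set of dimension $s$, and let $\nu=\mathcal H^s|_K$.

We first check that $K$ is a uniform Cantor set. Ahlfors regularity gives (P). By total disconnectedness, there is $\eta\in(0,r_*/4)$ such that chains in $K$ with steps below $\eta$ have diameter below $r_*/4$. Let $g$ be as in (S). By Koebe's theorem, $g(B(x,\eta))\supset B(g(x),cr)$ for $x\in B(q,r_*/2)$. So a chain starting at $p$ with steps below $cr$ lifts to a chain starting at $q$ with steps below $\eta$, and it stays in $B(p,r)$. This gives (D).

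The Green function $G$ with pole at infinity belongs to $\mathcal G^+(\mathbb C)$, by (P) and Wiener's criterion. We may take $\omega=\mu_G$. Suppose, for a contradiction, that $\dim_H\omega=s$.

A *model* is a triple $(D,\phi,w)$ in which $D$ is a disc centred on $K$, $\phi$ is univalent on $D$, and $w\in\mathcal G^+(D)$ satisfies $\mu_w=|\phi'|^s\nu$.

**Lemma 10.** *Let $v\in\mathcal G^+(D_0)$, $p_k\in K$, $r_k\to0$, $B(p_k,r_k)\subset D_0$ and $c_k>0$. Suppose that*
$$r_k^{-s}\int\psi_k\,d(c_k\mu_v-\nu)\to0\tag{18}$$
*whenever $\psi_k$ is supported in $B(p_k,r_k)$ with Lipschitz constant $O(1/r_k)$. Let $g_k$ be the maps given by (S) for $(p_k,r_k)$. Then there is a model in which $\phi$ is a subsequential limit of $\phi_k=(g_k-p_k)/r_k$.*

*Proof.* Pass to a subsequence along which the centres $q_k$ converge to $q$. By the theorems of Montel and Hurwitz, we may also assume that $\phi_k\to\phi$ locally uniformly on $B(q,r_*)$, with $\phi$ univalent.

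Put $w_k=c_kr_k^{-s}\,v\circ g_k$. For $\psi\in C_c^\infty(B(q,r_*))$, apply (18) to $\psi\circ g_k^{-1}$. The transformation rules for Riesz and Hausdorff measures give
$$\int\psi\,d\mu_{w_k}=\int\psi\,|\phi_k'|^s\,d\nu+o(1)\longrightarrow\int\psi\,|\phi'|^s\,d\nu.$$
By Lemma 5(b),(c), $w_k\le Cd^\alpha$ on a fixed small disc $D$ about $q$. With interior estimates, this gives local equicontinuity. A subsequential limit $w\ge0$ lies in $\mathcal G(D)$ and has Riesz measure $|\phi'|^s\nu\ne0$. So it is positive on the connected set $D\setminus K$. $\square$

### Step 1: a model exists

This step is Bourgain's argument [Bo], as used in [BZ]. Let $\mathcal D_n$ be the partition of $K$ by the components of $\{d<2^{-n}\}$. The partitions are nested. For $p\in Q\in\mathcal D_n$,
$$K\cap B(p,2^{-n})\subset Q\subset B(p,L2^{-n}).$$
So $\nu(Q)\asymp2^{-ns}$ and $\omega(Q)>0$. Put
$$A_k(Q)=\sum_{Q'\in\mathcal D_{n+k},\ Q'\subset Q}\left(\frac{\omega(Q')\,\nu(Q')}{\omega(Q)\,\nu(Q)}\right)^{1/2}.$$

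Suppose that for some $k\ge2$ we have $A_k(Q)\le1-1/k$ for all cells $Q$ of level at least $k$. Iteration gives $\varepsilon\in(0,s)$ such that
$$\sum_{Q\in\mathcal D_n}\sqrt{\omega(Q)\nu(Q)}\le C2^{-\varepsilon n}\qquad(n\in k\mathbb N).$$
The cells with $\omega(Q)\le2^{\varepsilon n}\nu(Q)$ then have total harmonic measure at most $C2^{-\varepsilon n/2}$. There are at most $C2^{(s-\varepsilon)n}$ other cells. The Borel–Cantelli lemma gives $\dim_H\omega\le s-\varepsilon$, contrary to our assumption.

So there are $n_k\ge k$ and $Q_k\in\mathcal D_{n_k}$ with $A_k(Q_k)>1-1/k$. By the Cauchy–Schwarz inequality,
$$\sum_{Q'\in\mathcal D_{n_k+k},\ Q'\subset Q_k}\left|\frac{\omega(Q')}{\omega(Q_k)}-\frac{\nu(Q')}{\nu(Q_k)}\right|\le2\sqrt{2/k}.$$
Take $p_k\in Q_k$, $r_k=2^{-n_k}$ and $c_k=\nu(Q_k)/\omega(Q_k)$. The test functions in (18) are uniformly bounded and oscillate by $O(2^{-k})$ on each $Q'$. So (18) holds for $v=G$, and Lemma 10 gives a model $(D,\phi,w)$.

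### Step 2: normalising the model

Suppose some portion of $K\cap D$ lies on a $C^1$ arc. Choose $p$ in that portion. Apply Lemma 10 to $w$ with $p_k=p$, $c_k=|\phi'(p)|^{-s}$ and any $r_k\to0$. The new limit map sends the part of $K$ in its domain into a line parallel to the tangent at $p$. After a rigid motion, this line is $\mathbb R$.

In either case, pass to the coordinate $\phi$. Let $X$ be the image of a small compact open neighbourhood, in $K$, of the centre of $D$. It is a uniform Cantor set. From now on the spaces $\mathcal G$ refer to $X$. On a small disc $D'$ centred on $X$, the function $v=w\circ\phi^{-1}$ satisfies
$$v\in\mathcal G^+(D'),\qquad\mu_v=\mathcal H^s|_{X\cap D'},$$
and one of the following holds:

* (a) no portion of $X\cap D'$ lies on a $C^1$ arc;
* (b) $X\cap D'\subset\mathbb R$.

In case (b), replace $v$ by its even part, which has the same Riesz measure.

### Step 3: two contractions

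Choose a finite $r_*/4$-dense set $\{q_i\}\subset K$ and put $D_i=B(q_i,r_*/2)$. Every disc $B(q,r_*)$ with $q\in K$ contains some $D_i$.

For an open set $Y$ meeting $K$, let $I(Y)$ be the set of indices $i$ for which some $K$-map sends $D_i$ into $Y$. By (S), it is nonempty. Among the open subsets of $\phi^{-1}(D')$ that meet $K$, choose $Y$ with $I(Y)$ minimal. Then $I(Y')=I(Y)$ for every open $Y'\subset Y$ meeting $K$.

Fix $i\in I(Y)$ and a $K$-map $f_0:D_i\to Y$. Choose two disjoint discs centred on $K$ and compactly contained in $f_0(D_i)$. There are $K$-maps $f_1,f_2$ from $D_i$ into these two discs.

Transport the maps $f_j\circ f_0^{-1}$ by $\phi$. We obtain a simply connected domain $U\subset D'$ meeting $X$, and $X$-maps $g_1,g_2:U\to U$ with disjoint, relatively compact images. By the Schwarz lemma, each has an attracting fixed point in $U$. The two fixed points are distinct.

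### Step 4: the contractions are affine

The function $u_j=v\circ g_j$ lies in $\mathcal G^+(U)$ and satisfies
$$\Delta u_j=|g_j'|^s\,\Delta v.$$
The factor $|g_j'|^s$ is locally Lipschitz. Take a disc $B\subset U$ centred on $X$.

In case (a), Theorem 2(1) applies on $B$. In case (b), $g_j$ is real on $X\cap B$, hence on $\mathbb R\cap B$. So $u_j$ is even on $B$, and Theorem 2(2) applies. In both cases, by unique continuation,
$$v\circ g_j=\lambda_jv\ \text{ on }U,\qquad|g_j'|^s=\lambda_j\ \text{ on }X\cap U,\tag{19}$$
for some $\lambda_j>0$.

In case (a), $g_j''$ vanishes on $X\cap U$. Otherwise a portion of $X$ would lie on a regular level curve of $|g_j'|$. In case (b), $(g_j')^2$ is constant on $X\cap B$. Either way, the identity theorem shows that $g_j(z)=a_jz+b_j$, with $0<|a_j|<1$.

### Step 5: contradiction

We finish with Volberg's translation argument [V1], as in [BZ]. By (19), the formula $\tilde v=\lambda_1^{-n}\,v\circ g_1^n$ on $g_1^{-n}(U)$ extends $v|_U$ to all of $\mathbb C$. The zero set $Z$ of $\tilde v$ is nonempty, closed and locally an affine copy of part of $X$. So it is totally disconnected. The function $\tilde v$ is harmonic off $Z$.

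The set $Z\cup g_2^{-1}(Z)$ is also closed and totally disconnected, so its complement is connected and dense. The identity $\tilde v\circ g_2=\lambda_2\tilde v$ therefore extends from $U$ to $\mathbb C$. Thus $Z$ is invariant under the group generated by $g_1$ and $g_2$.

Since the fixed points differ, the commutator of $g_1$ and $g_2$ is a translation by some $b\ne0$. Conjugating by $g_1^n$ gives translations by $a_1^nb\to0$. The closed group of translations preserving $Z$ is therefore not discrete, so it contains a line. Then $Z$ contains a line, which is impossible. This proves Theorem 4. $\square$
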